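# The approximation ratios of RePair, Greedy and LongestMatch

Claude

*Autonomous unpublished manuscript*

**Abstract.** RePair, Greedy and LongestMatch are the three classical global grammar compressors. Since 2005 the best upper bound on their approximation ratios has been $O((n/\log n)^{2/3})$, and no superlogarithmic lower bound has been known. We show that RePair has ratio $2^{(\log n)^{1/2+o(1)}}$, that LongestMatch has ratio $2^{\Theta(\sqrt{\log n})}$, and that Greedy has ratio at least $n^{1/5-o(1)}$. Thus RePair and LongestMatch are $n^{o(1)}$-approximations, Greedy is not, and none of the three is a polylogarithmic approximation.

## 1. Introduction

A *grammar* for a word $w$ is an acyclic context-free grammar, with one rule per nonterminal, that generates $w$. Its *size* is the total length of its right-hand sides, and $g(w)$ is the minimum size. Following Charikar et al. [5], the *approximation ratio* $\alpha(n)$ of a compressor is the maximum of (output size)$/g(w)$ over words of length at most $n$ over any alphabet. Logarithms are binary.

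A *global algorithm* [5] starts with the rule $S\to w$. The *count* of a string is its maximum number of non-overlapping occurrences in the right-hand sides. A *repeat* is a string with length and count at least 2. It is *maximal* if no longer string has at least the same count. A step chooses a maximal repeat $v$, replaces its occurrences from left to right by a new nonterminal, and adds a rule for that nonterminal. The algorithm stops when there is no repeat.

- **RePair** [13] chooses $v$ with the largest count.
- **Greedy** [2] maximizes the saving, which is $(\mathrm{count}-1)(|v|-1)-1$.
- **LongestMatch** [11] chooses a longest $v$.

For the last two, the best repeat is automatically maximal. The original RePair always replaces a most frequent *pair*. This is byte-pair encoding [7], run until no pair repeats.

Charikar et al. proved the upper bound $O((n/\log n)^{2/3})$ for all global algorithms. They called this class "one of the most interesting topics related to the smallest grammar problem". That bound has not been improved for any of the three algorithms. The best previous lower bounds were:

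- $\Omega(\log n/\log\log n)$ for RePair, by Bannai et al. [3];
- $\Omega(\log n/\log\log n)$ for Greedy, by Hucke [8];
- $\Omega(\log\log n)$ for LongestMatch, by Charikar et al. [5].

De and Kempa [6] developed grammar boosting to work around this gap, noting that RePair "has resisted all attempts to prove an upper bound on its approximation ratio for over 20 years".

**Theorem 1.** *For every way of breaking ties:*

*(a)* $\;2^{\Omega(\sqrt{\log n})}\le\alpha_{\rm RePair}(n)\le 2^{O(\sqrt{\log n\,\log\log n})}$, *for both versions of RePair;*

*(b)* $\;\alpha_{\rm Greedy}(n)=\Omega(n^{1/5}/\log^3 n)$;

*(c)* $\;\alpha_{\rm LongestMatch}(n)=2^{\Theta(\sqrt{\log n})}$.

The upper bounds hold over all alphabets. The lower bounds use growing alphabets, as does [8], whereas the bound of [3] holds for binary words.

Theorem 1 also applies to the questions of [6]. Building on [1], that paper shows, under the $k$-Clique conjecture, that context-free parsing and unweighted RNA folding over a constant alphabet remain hard on words that a compressor of ratio $O(n^\varepsilon)$ reduces to size $O(n^\delta)$, provided $\delta>\varepsilon$. For RePair and LongestMatch this now holds for every $\delta>0$. Boosting required growing alphabets and, for RNA folding, weights.

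## 2. Preliminaries

The *gaps* of a word are its two ends and the positions between its letters. An *interval* is the part between two gaps. It *covers* the gaps in its interior. When we count *runs*, we count maximal blocks of equal symbols.

**Fact 2** ([5, 10]). *There is a set of at most $g(w)$ gaps such that every factor of $w$ of length at least 2 has an occurrence covering one of them. Hence $w$ has at most $\ell g(w)$ distinct factors of length $\ell$.*

To see this, fix one node of the derivation tree for each rule and take the gaps between its children.

**Fact 3** (compare [8]). *If the start rule of a global algorithm is $S\to x$ at some time, then the output has size at least $g(x)$, where the symbols of $x$ are regarded as letters.*

Indeed, deleting from the output the non-start rules that existed at that time leaves a grammar for $x$.

**Lemma 4.** *Every output of the maximal-repeat version of RePair is within a factor 2 in size of some output of the pair version.*

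*Proof.* Assume inductively that all repeats lie only in the start rule. The chosen string $v$ has the largest count $f$ of any pair, so no pair has two disjoint occurrences in $v$.

If $v$ contains a pair of unequal symbols, that pair occurs only in the $f$ replaced copies of $v$. Merge it and then extend it to $v$ one symbol at a time. Each merge has count $f$ and is a legal pair step. Otherwise $v$ is $aa$ or $aaa$. In the latter case all runs of $a$ have length 1 or 3, and two pair steps suffice.

Afterwards no pair of $v$ occurs in the start rule, and none can reappear. This maintains the assumption. One rule of size $|v|$ has been simulated by $|v|-1$ rules of size 2. ∎

From now on RePair means the pair version, with arbitrary tie-breaking.

## 3. The upper bound for RePair

RePair can parse two copies of a factor differently, because a disagreement at one end can travel inward. The main observation, Lemma 6, is that a disagreement travelling far leaves behind pairs of much smaller count. These pairs block further disagreements for a long time. We deduce that the compressibility of the current word deteriorates only polylogarithmically while the largest count falls by a large factor. Tracking the compressibility of the current word is in the spirit of Jeż's recompression [9].

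### 3.1 Tokens

Fix an execution on $w=w_0$, of length $n$. Step $s$ makes $T_s$ replacements and turns $w_{s-1}$ into $w_s$. Time $s$ is the moment after step $s$. We have $T_1\ge T_2\ge\cdots$, since step $s$ raises the count of no old pair and creates only $T_s$ copies of its new symbol.

The same list of steps can be applied to any word $u$ over the symbols existing at some time. We may process $u$ *alone* or *in a context*, that is, as a factor of a longer word. The steps group the letters into *tokens*. A gap is *alive* if no token covers it. An interval is *intact* if both its ends are alive. Its *content* is the word formed by the tokens lying inside it.

**Lemma 5.** *(i) The content of an intact interval is the result of processing that interval alone. In particular, if two gaps of $u$ are alive in two contexts, the tokens between them agree.*

*(ii) If an interval of length at most $n$ has content with $r$ runs at some time, its content has $O((r+1)\log n)$ runs at all later times.*

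*Proof.* Part (i) is the usual locality of byte-pair encoding (compare [4]): a left-to-right scan starts afresh at each gap that it does not delete.

For (ii), by (i) it suffices to show that $a^m$, processed alone, always has $O(\log n)$ runs. It always has the form $X^j\tau$ with $j\ge0$, where $X$ stands for $2^e\le m$ letters and $|\tau|\le e$. Indeed, only a replacement of $XX$ in the initial run can lengthen $\tau$. It does so by at most one symbol, and it increases $e$ by one. ∎

### 3.2 Synchronization

Fix an integer $1\le\lambda\le\log n$ and put $\Lambda=2^\lambda$. A *phase* consists of the steps with $F/2<T_s\le F$, for a power of two $F$. An *epoch* consists of $\lambda$ consecutive phases, so its steps satisfy $\varphi<T_s\le\Lambda\varphi$ for some $\varphi$. Fix an epoch.

An alive gap between tokens $x,y$ is *hot* at time $t$ if some later step of the epoch replaces a pair $AB$ such that, written in the symbols existing at time $t$, $A$ ends with $x$ and $B$ begins with $y$. Other alive gaps are *cold*. Coldness depends only on $x,y,t$. In every context, a cold gap stays alive and cold until the end of the epoch.

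**Lemma 6.** *There is an integer $L=O(\Lambda\log n)$, $L\ge2$, with the following property. Process a word $u$ in two contexts from the start of the epoch to a time in the epoch. Suppose no interior gap of $u$ is alive in both contexts, and together they have at most four cold interior gaps. Then the content of $u$ has fewer than $L$ runs in each context.*

*Proof.* Drop the first and last letters of $u$, which changes each content by at most two tokens. Call a gap *common* if it is alive in both contexts. Initially all gaps are common, and finally none is. The *core* is the interval between the first and last common gaps. Its tokens agree in both contexts.

A step replacing $AB$ can delete the left end of the core only if the core begins with $B$. The gap after this initial run of $B$'s, if interior to the core, survives the step in both contexts. So the piece that the core loses on the left is a power of one token. The same holds on the right. The core can disappear only when it is empty or a single run.

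Thus $u$ consists of left pieces, at most one central run, and right pieces. We analyze the left pieces; the right pieces are symmetric.

Let the left pieces be lost at steps $s_1<\dots<s_m$. Let piece $i$ be a power of $x_i$ ending at gap $b_i$. For $i<m$, the gap $b_i$ is interior to the core just before step $s_i$. It then separates the same pair $x_iy_i$ in both contexts. Step $s_{i+1}$ deletes $b_i$ in at least one context.

Suppose that step deletes $b_i$ in both. The token to its left is then the same in both contexts. This token starts outside $u$, since $b_i$ is the first common gap. So pieces $1,\dots,i$ contribute nothing to either content, and we discard them. For every remaining $i<m$, the gap $b_i$ survives step $s_{i+1}$ in one context.

*Indices with $x_i\ne y_i$.* The word $w_{s_i-1}$ has at most $T_{s_i}$ gaps with pair $x_iy_i$, and step $s_{i+1}$ deletes $T_{s_{i+1}}$ of them. If the surviving copy of $b_i$ were still hot, a later step would delete more than $\varphi$ further such gaps. So either that copy is cold, or
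$$T_{s_i}-T_{s_{i+1}}>\varphi .$$
There are therefore at most $\Lambda+4$ such indices.

*Indices with $x_i=y_i\ne x_{i+1}$.* Here the symbol $x_{i+1}$ was created at step $s_i$ or later, so the execution makes at most $T_{s_i}$ copies of it. Unless $i+1=m$ or $i+1$ is of the previous kind, we have $x_{i+1}=y_{i+1}$. Then the symbol created at step $s_{i+2}$ contains two copies of $x_{i+1}$, so $T_{s_{i+2}}\le T_{s_i}/2$. This happens at most $2\lambda$ times.

Hence $x_i\ne x_{i+1}$ for only $O(\Lambda)$ remaining indices. Consecutive pieces with the same symbol formed one run just before the first of them was lost, since that symbol already existed. Lemma 5(ii) finishes the proof. ∎

Call an interval *short* if its content has $O(L\log n)$ runs.

### 3.3 One phase

Consider the phase with $F/2<T_s\le F$, and regard the symbols at its start as letters. A new symbol has at most $F$ copies, so it occurs at most once in the rules of the phase. These rules therefore form a forest of binary trees. The word spelled by the leaves of a tree is a *tree word*, and we identify nodes with intervals of it.

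Each root has more than $F/2$ copies at the end of the phase. So no pair has two disjoint occurrences in the tree words, since its count would have exceeded $F$. Consequently:

> (∗) Runs in tree words have length at most 3. Every factor of length at least 2 occurs only once among all tree words, except for $aa$ inside a run $aaa$.

In any word processed through the phase, every token that is created spells a node.

**Lemma 7.** *Let $v$ be a word at the start of the phase, with gaps $0,\dots,|v|$. There are a gap $x$ and a set $E$ of at most nine gaps in $[0,x]$ such that:*

- *the prefix $[0,x]$ has at most three letters or is a factor of a tree word;*
- *in every context in which some gap of $v$ survives the phase, a gap of $E$ survives.*

*The mirror statement also holds.*

*Proof.* If $v$ does not begin with a four-letter factor of a tree word, take $x=\min(3,|v|)$ and $E=\{0,\dots,x\}$.

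Otherwise these four letters occur at a unique place in a tree word $H$. Align $v$ with $H$ there, and let $x$ be the length of the longest matching prefix of $v$. Let $z$ be the last gap in $[4,x-3]$ such that every node covering $z$ also covers gap $0$. Put
$$E=\{0,1,2,3,\;x-2,x-1,x,\;z,z+1\},$$
omitting the last two elements if $z$ does not exist.

Let $e$ be the first surviving gap, and suppose $e\notin E$. The token ending at $e$ covers gap $0$ and contains the first four letters. By (∗) it is a node of $H$ in its own place. Thus $4\le e\le x-3$. Every node covering $e$ contains this node, so $z$ exists and $e<z$.

Suppose a token $K$ covers $z$. By (∗), it spells a node of $H$. It is not in that node's own place, since it would then cover $0$ and hence $e$. So $z$ lies inside a run $aaa$, and $K$ is displaced by one letter. The match includes this run and the letter on each side of it, both different from $a$. This forces $K=aa$, and so $z+1$ survives.

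The argument did not use the direction of scanning, so the mirror statement follows. ∎

A *tree interval* for $H$ is an interval that is intact at the start of $H$'s phase and whose content at that moment is a factor of $H$.

**Lemma 8.** *Let $t$ be a time in the epoch at or after the end of $H$'s phase. At time $t$:*

*(i) In the content of a tree interval for $H$, every factor with at least $L$ runs covers a cold gap.*

*(ii) There is a set $\mathcal W(H)$ of $O(|H|)$ words such that every tree interval for $H$ splits into $O(1)$ intervals, each short or* canonical. *Canonical means that all factors of its content are prefixes of words in $\mathcal W(H)$, or all are suffixes of such words.*

*Proof.* For (i), apply Lemma 6 with a second context in which all of $H$ has become one token.

For (ii), let $t'$ be the end of the phase. For each gap $p$ of $H$, define three token sequences:

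- $\pi_p$, the result at time $t'$ of processing the suffix from $p$ alone;
- $\sigma_p$, the partition of that suffix into maximal nodes;
- $\rho_p$, the partition of the prefix up to $p$ into maximal nodes.

The first two families are closed under taking suffixes, and the third under taking prefixes. Let $\mathcal W(H)$ consist of all these sequences, each processed alone from time $t'$ to time $t$.

At time $t'$, the content of a tree interval is the result of processing some factor $[p,q]$ of $H$ alone. By (∗), each resulting token is either a node in its own place or a displaced $aa$ in a run $a_1a_2a_3$ of three $a$'s. Call the latter a *stray*. A stray is not merged again in the phase. A node inside $[p,q]$ is built exactly when it contains no letter of a stray.

If the tree has the node $a_1a_2$, left-to-right replacement produces the stray $a_2a_3$ only when the factor starts at $a_2$. By removing at most one initial token, we may assume that the factor does not start at such a letter.

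If the tree has the node $a_2a_3$, the stray $a_1a_2$ arises exactly when both its letters are present and $a_1$ is still unmerged at the step replacing $aa$. Any node that could absorb $a_1$ earlier ends with $a_1$. Whether that node is built depends only on $p$ and on the strays further left.

By induction from left to right, the strays of $[p,q]$ are the strays of $\pi_p$ that lie in $[p,q]$. Let $p'$ be the end of the last one, or $p'=p$ if there is none. Up to $p'$ the content is a prefix of $\pi_p$. The rest is the partition of $[p',q]$ into maximal nodes, which is a prefix of $\sigma_{p'}$ followed by a suffix of $\rho_q$.

Cut each of these three parts at its first and last interior gaps that are cold at time $t'$. By (i) and Lemma 5(ii), the outer portions are short, as is a part with no such gap. The same two gaps are cold in the full sequence $\pi_p$, $\sigma_{p'}$ or $\rho_q$. Hence the middle portion evolves exactly as it does there. It is canonical by Lemma 5(i) and the closure properties above. ∎

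### 3.4 One epoch

**Lemma 9.** *Let $u$ be a word at the start of the epoch, and let $t$ be a phase boundary of the epoch. There is a set of $O(\lambda^2)$ intervals of $u$, called* templates, *with the following property. In every context, $u$ splits into $O(\lambda)$ intervals, each of which is short at time $t$, a tree interval of a phase completed by time $t$, or a template that is intact at time $t$.*

*Proof.* We proceed phase by phase, maintaining a set of intervals called *cells*. A cell is either *free*, or *pinned* at one end. There is at most one free cell.

In each context, the part of $u$ not yet split off consists of the free cell or of at most two pinned cells. These cells are currently intact in that context, and their pinned ends stay alive throughout the epoch. Initially $u$ is the free cell.

Consider one cell during one phase. By Lemma 5(i), its initial content $v$ is the same in all contexts using it. Apply Lemma 7 at each unpinned end. Split off the resulting prefix and suffix, which are short or tree intervals. If they overlap, the cell is finished. Otherwise an interval $[x,y]$ remains.

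By Lemmas 7 and 5(i), the set of surviving gaps in $[x,y]$ has only $O(1)$ possible values, which we call *patterns*. The *inner* gaps of a pattern are all but its first and last. The pattern determines which inner gaps are cold at the end of the phase. Lemma 6 applies to two patterns on any subinterval that covers no cold inner gap of either.

*A pinned cell, say with $y$ pinned.* For a pattern $G$, let $c(G)$ be its first cold inner gap, or $y$ if there is none. If $G$ has fewer than $L$ runs in $[x,c(G)]$, split off that interval as short and make $[c(G),y]$ a template.

Take two of the remaining patterns, with $c(G)\le c(G')$. By Lemma 6 they share a gap before $c(G)$, and both have fewer than $L$ runs before their first shared gap. From that gap to $y$ they coincide. For fixed $G$, take the rightmost of these first shared gaps over all $G'$. It is the first gap $x'$ common to all remaining patterns, so it does not depend on $G$. Thus $[x,x']$ is short in all of them, and $[x',y]$ is the single successor cell, again pinned.

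*The free cell.* For a pattern with a cold inner gap, cut the interval between its first and last gaps at that cold gap. This gives two cells pinned there.

Two patterns without cold inner gaps coincide between their first and last shared gaps. They have fewer than $L$ runs on each side of this interval of agreement, or fewer than $L$ in total if they share no gap. Fix such a pattern $G$ and intersect its intervals of agreement with all the others. If the intersection is empty, $G$ has at most $2L$ runs and $[x,y]$ is short. Otherwise the intersection is spanned by the gaps common to all these patterns, so it does not depend on $G$. It becomes the new free cell, and the two sides are short.

Each phase adds $O(1)$ pinned cells, and each cell yields $O(1)$ templates per phase. Each context receives $O(1)$ new intervals per phase. Intervals split off with $O(L)$ runs are still short at time $t$, by Lemma 5(ii). At time $t$, declare all remaining cells to be templates. ∎

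### 3.5 Counting

Let $R(x)$ be the word whose letters are the runs of $x$. Let $d_\ell(x)$ be the number of distinct length-$\ell$ factors of $R(x)$, and put
$$D(x)=\max\Bigl\{1,\ \max_{\ell\ge L}\,d_\ell(x)/\ell\Bigr\}.$$
An *$\ell$-window* is a factor consisting of $\ell$ whole runs and one more symbol on each side. Applying Fact 2 to windows gives $D(w)=O(g(w))$.

**Lemma 10.** *If the epoch starts at time $s$ and $t$ is one of its phase boundaries, then $D(w_t)=O(D(w_s)\log^6 n)$.*

*Proof.* Write $D=D(w_s)$ and $r=R(w_s)$.

*Covering families.* For each $m=L,2L,4L,\dots$ we construct a family $\mathcal F_m$ of $O(D)$ factors of $r$, each of length at most $2m$. Every interval of $r$ of length at most $m$ will lie in an occurrence of a member. The construction follows the block-tree argument of [12].

Consider the leftmost occurrences of the length-$3m$ factors. Any length-$6m$ interval containing one of them is itself a leftmost occurrence. Hence a set of them whose starting points are more than $3m$ apart has at most $d_{6m}(w_s)/(3m)+O(1)=O(D)$ members. So together they contain only $O(D)$ intervals of the form $[im,(i+2)m]$.

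Let $\mathcal F_m$ consist of the factors at these intervals, together with the prefix and suffix of $r$ of length $\min(2m,|r|)$. A length-$m$ interval not contained in this prefix or suffix can be extended by $m$ letters on both sides. In the leftmost occurrence of the extension, the middle third lies in some $[im,(i+2)m]$ inside that occurrence. This proves the covering property.

*Models and marks.* Regard each $u\in\mathcal F_m$ as a factor of $w_s$ and apply Lemma 9. For each template that is intact at time $t$ in some occurrence of $u$, fix one such copy in $w_s$. Call it a *model of level $m$*. It meets at most $2m$ runs of $w_s$. Stop at the first $m$ with $2m\ge|r|$, and let $w_s$ itself be the model of that level.

Cover each model of level $m>L$ by four occurrences of members of $\mathcal F_{m/2}$. Split each of these by Lemma 9. Call a tree word *long* if its length is at least $6(L+1)$. Split the tree intervals of long tree words further by Lemma 8; the other tree intervals are already short.

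*Mark* all resulting endpoints, all resulting short intervals, and all models of level $L$. The number of marks is at most some
$$a=O(D\lambda^3\log n)=O(D\log^4 n).$$
Each mark meets $O(L\log n)$ runs of $w_t$.

*Every window of $w_t$ has an occurrence that touches a mark or lies in a canonical interval.* To see this, choose an occurrence inside a model of the lowest possible level. If it touches no mark, it lies within a single interval of one of the four splittings, and that interval is not short. Nor is it an intact template, since by Lemma 5(i) the window would then occur in a model of lower level. So the interval is canonical.

At most $O(a(\ell+L\log n))$ occurrences of $\ell$-windows touch marks. For a window in a canonical interval of $H$, its $\ell$ whole runs are the first or last $\ell$ runs of a word in $\mathcal W(H)$. Therefore
$$d_\ell(w_t)=O\Bigl(a(\ell+L\log n)+\sum_{H\text{ long}}|H|\Bigr),\tag{1}$$
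where $H$ ranges over the tree words of the epoch's phases up to time $t$.

*Long tree words.* Consider one of these phases, starting at time $t'$. By (∗), a long tree word $H$ contains at least $|H|/3-L-1\ge|H|/6$ $L$-windows, and all such windows of the phase are distinct. They occur in $w_{t'}$ and cover only hot gaps. By Lemma 8(i), none of them lies in a canonical interval at time $t'$.

Apply the construction above at time $t'$. Each of these windows has an occurrence touching a mark, so there are $O(aL\log n)$ of them. The sum in (1) is thus $O(\lambda aL\log n)$. For $\ell\ge L$ we obtain $d_\ell(w_t)=O(\ell D\log^6 n)$. ∎

*Proof of the upper bound in Theorem 1(a).* There are $O(\log n/\lambda)$ epochs. So at every phase boundary,
$$D(w_t)\le g(w)\,(\log n)^{O(\log n/\lambda)}.$$
The word $w_t$ has at most $L^2D(w_t)$ distinct pairs of unequal symbols, and hence $O(L^2D(w_t))$ distinct pairs in all.

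The next phase has $\sum_H(|H|-1)$ steps. By (∗), this is at most twice the number of distinct pairs. In the final word each pair occurs at most twice. The output therefore has size at most
$$g(w)\cdot4^{\lambda}\cdot(\log n)^{O(\log n/\lambda)}.$$
Take $\lambda=\lceil\sqrt{\log n\log\log n}\,\rceil$. ∎

## 4. Lower bounds for RePair and Greedy

We force the algorithm to translate shifted copies of the same words into disjoint alphabets, after which it must pay for each copy separately. Shifted copies are used against Bisection in [5], and auxiliary words steer global algorithms in [6, 8].

Let $m=2^h$, and let $Y$ be the set of the $m$ binary sequences $y_1y_2\cdots$ with period $h$. Each input contains one *target* word for every $y\in Y$ and every shift $0\le s<m$.

We will show that at some time every target consists of $m$ symbols, the $j$-th of which determines $(s,j,y_j)$. The start rule then has at least $m^2(m-h+1)$ distinct factors of length $h$. By Facts 2 and 3,
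$$\text{output size}=\Omega(m^3/h).\tag{2}$$

The input also contains *gadgets*. The gadget for a word $C$ with weight $\omega$ is
$$(C\#_1)^{\omega/4}(C\#_2)^{\omega/4}(C\#_3)^{\omega/4}(C\#_4)^{\omega/4},$$
with four separators private to it. Given a nonterminal for $C$, it costs $O(\log\omega)$ in a grammar. Targets and gadgets are joined by letters that occur only once.

A gadget is *finished* when its copies of $C$ have become single symbols. From then on, every pair in it, or in rules created from it, contains a symbol private to it. Steps on such strings affect nothing else, and we ignore them.

### 4.1 RePair

For $1\le i<m^2+m$, let the $i$-th letter of a word $U_y$ be $(i,y_{i/m})$ if $m\mid i$, and $(i,0)$ otherwise. The targets are the factors $U_y[s+1..s+m^2]$.

For $1\le k\le h$, a *block of level $k$* is a length-$2^k$ factor of some $U_y$. There are at most two per starting position, so fewer than $M=4m^2$ per level. Number them $\nu=0,1,\dots$ in order of starting position. Give block $(k,\nu)$ a gadget of weight
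$$(2M-\nu)Q_k,\qquad Q_k=(256m^5)^{h-k+1}.$$
The gadgets of level $k$ have total length at most $64m^5Q_k$. Hence $Q_k$ exceeds the total length of the targets and all gadgets of higher levels.

We claim that RePair turns the blocks into symbols in lexicographic order of $(k,\nu)$, with the following invariant. When $(k,\nu)$ is next, cut every target, and every block copy in an unfinished gadget, into pieces of length $2^k$ from its left end. Then a piece that precedes $(k,\nu)$ is one symbol, and every other piece is two symbols, one for each half.

Let $\omega$ be the weight of $(k,\nu)$. The pair spelling this block has count at least $\omega>MQ_k$. Every competing pair falls into one of three cases.

- It spells a later block of level $k$. Its count is less than $(\omega-Q_k)+Q_k$.
- It contains a separator of a level-$k$ gadget. Its count is at most $MQ_k/2$.
- It occurs only in targets and higher-level gadgets. Its count is less than $Q_k$.

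So RePair chooses the intended pair. No occurrence of this pair straddles two pieces, because the first piece would start at an earlier position and would already be one symbol. The invariant is preserved.

After level $h$, the targets have the form needed for (2).

For a small grammar, build each block from its two halves. All blocks and gadgets then cost $O(m^2h^3)$. Each word $U_y[m+1..m^2]$ consists of $m-1$ blocks, and each target is such a word with $O(h)$ blocks or letters added. Thus $g=O(m^2h^3)$, and the ratio is $\Omega(2^h/h^4)$. The input has length $2^{O(h^2)}$. This completes Theorem 1(a). ∎

### 4.2 Greedy

**The input.** Take *centre* letters $z_{j,b}$ for $1\le j\le m$ and $b\in\{0,1\}$. Take *fillers* $f_0,\dots,f_m$, each a word of $m-1$ letters. All these letters are distinct. For a *radius* $0\le\theta<m$, put
$$C(j,b,\theta)=(\text{last }\theta\text{ letters of }f_{j-1})\;z_{j,b}\;(\text{first }\theta\text{ letters of }f_j).$$
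The target for $(y,s)$ is $\prod_{j=1}^m C(j,y_j,\rho_j)$, where $\rho_j=s$ for odd $j$ and $\rho_j=m-1-s$ for even $j$. Consecutive centres in a target are thus separated by one whole filler.

Let $\operatorname{low}(\theta)$ be the largest power of two dividing $\theta$. For $\theta\ge1$, give $C(j,b,\theta)$ a gadget of weight $\operatorname{low}(\theta)W_j$, where
$$\Delta=16m,\qquad W=2(h+1)m\Delta,\qquad W_j=W+(m-j)\Delta .$$
Since $\sum_\theta\operatorname{low}(\theta)=mh/2$, the input has length $O(m^5h^2)$.

The input has a grammar of size $O(m^2h)$. Each $C(j,b,\theta)$ extends the previous one by two letters, and each gadget costs $O(h)$. The part of a target from its first centre to its last depends only on $y$ and costs $O(m)$. The rest is a suffix of $f_0$ and a prefix of $f_m$.

**The invariant.** We show that Greedy passes through stages $(c,j)$, for $c=m/2,m/4,\dots,1$ and, within each $c$, for $j=1,\dots,m$. In stage $(c,j)$ it creates, in some order, symbols for the words $C(j,b,\theta)$ with $\operatorname{low}(\theta)=c$.

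Call $\theta$ *done* for $(j,b)$ if $\theta=0$ or that symbol has been created. The invariant is:

> Each constituent $C(j,b,\rho)$ of a target or an unfinished gadget appears as the *centre symbol* for the largest done radius $\theta\le\rho$, with $\rho-\theta$ letters on each side. The rule for a done radius $\rho>0$ has the same form, with the largest done $\theta<\rho$.

Suppose the invariant holds during stage $(c,j)$. For any $(j',b,\theta)$ that is not done and has $\operatorname{low}(\theta)=c$, its *intended string* is the centre symbol for $\theta-c$ with $c$ letters on each side.

For a string $v$, put $\ell=|v|-1$. Greedy maximizes the score $(\mathrm{count}-1)\ell$. Let $\Gamma(v)$ be $\ell$ times the count of $v$ in unfinished gadgets.

Divide the $m$ gaps of each filler into consecutive groups of $2c$. All multiples of $2c$ are done. So within a target, a copy in a gadget, or a rule, the gaps of a filler that still separate two of its symbols lie in a single group. In a target, this group determines $\lfloor s/2c\rfloor$.

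**Targets and rules contribute little.** A string $v$ with $\ell\ge1$ occurs at most once per target, and for at most $2c$ shifts. If it has $k$ centre symbols, then $\ell\le2c(k+1)$, and it occurs for at most $m/2^{\min(k,h)}$ sequences $y$. The targets therefore add at most $4c^2(m+1)\le8c^2m$ to its score.

The string occurs in at most four rules, one for each centre letter adjacent to a given filler, and then $\ell\le4c$. Hence
$$\operatorname{score}(v)\le\Gamma(v)+8c^2m+16c.\tag{3}$$

**The gadget contribution.** Let $d$ range over the powers of two up to $c$. Put $\mu_1=1$, and $\mu_d=d/2$ for $d>1$. Every unfinished radius satisfies $\operatorname{low}(\theta)=\sum_{d\mid\theta}\mu_d$.

For $v$ without separators, let $N_d$ be the number of unfinished gadgets that contain $v$ and have radius divisible by $d$. Let $W^*$ be the largest $W_{j'}$ among the unfinished gadgets containing $v$, or $0$ if there is none. Then
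$$\Gamma(v)\le W^*\sum_d\mu_d\,\ell N_d .$$
We claim that $\ell N_d\le2c^2/d$, and that $\ell N_c\le2c-1$ unless $v$ is intended. Only two kinds of strings without separators occur in unfinished gadgets.

- *One centre symbol.* Let $a$ be the number of letters on its longer side. Then $\ell\le2a$ and $N_d\le(2c-a)/d$. Also $N_c\le1$, and $N_c=1$ only if $v$ is a factor of an intended string.
- *Filler letters only.* Let its group have $a$ gaps before, and $a'$ gaps after, those covered by $v$, so that $a+a'=2c-\ell$. Each of the two centre letters on the left contributes at most $a'/d$ to $N_d$, and each on the right at most $a/d$. So $N_d\le2(2c-\ell)/d$. Intended strings from the two sides use disjoint halves of the group. Hence $N_c\le2$, and $N_c>0$ implies $\ell\le c-1$.

The claim follows. Put
$$S=\sum_d\mu_d\,\frac{2c^2}{d}=c^2(2+\log c),\qquad\text{so that}\quad 2c^2\le S\le(h+1)c^2 .$$
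An intended string with index $j'$ has $N_d=c/d$ and $\Gamma=SW_{j'}$. For a string that is not intended there are three cases.

- If $N_c>0$, it lies in a gadget of index at least $j$, so $W^*\le W_j+\Delta$. Then $\Gamma\le(S-c/2)(W_j+\Delta)$.
- If $N_c=0$, then $\Gamma\le(S-c^2)(W_j+m\Delta)$.
- If it contains a separator, then $\Gamma$ is at most the current length of a quarter of its gadget, plus $4c$ for an overhang into the next quarter, provided it is a repeat. A repeat cannot contain two different separators, since consecutive different separators occur only once. A quarter has length at most $c^2(W_j+m\Delta)\le(S-c^2)(W_j+m\Delta)$.

By the choice of $W$, both $(S-c/2)(W_j+\Delta)$ and $(S-c^2)(W_j+m\Delta)$ are at most $SW_j-S\Delta$. So is $SW_{j'}$ for $j'>j$.

An intended string of index $j$ has score at least $SW_j-2c$. Since $S\Delta\ge32c^2m>8c^2m+22c$, inequality (3) shows that Greedy chooses such a string.

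**The effect of the step.** Let the chosen string belong to $(j,b,\theta)$. The invariant is clearly preserved in gadgets and rules.

A target contains its centre symbol exactly when $y_j=b$ and $\theta-c\le\rho_j<\theta+c$. If $\rho_j\ge\theta$, the whole string is present and is replaced. If $\rho_j<\theta$, there are fewer than $c$ filler letters immediately to the left of the centre symbol. For $j=1$ this is immediate. For $j>1$, stage $(c,j-1)$ is complete, so the preceding centre symbol has radius $m-\theta$. That leaves $m-1-(m-\theta)-(\theta-c)=c-1$ letters. Such a target is therefore unchanged, as the invariant requires.

After the last stage, (2) applies. The ratio is $\Omega(m/h^2)$ on an input of length $O(m^5h^2)$. This proves Theorem 1(b). ∎

## 5. LongestMatch

During LongestMatch, no repeat contains a nonterminal, and the chosen lengths never increase. Indeed, after a step, a repeat containing the new nonterminal would expand to a repeat longer than the one just chosen. Every other repeat was already a repeat before the step.

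A *segment* is a maximal factor of a right-hand side consisting of terminals. A *cut* is the replacement of one occurrence. Each cut leaves a nonterminal occurrence that is never removed. After $N$ cuts there are at most $1+2N$ segments. At the end, each pair of terminals occurs at most twice. So if $N$ is the total number of cuts, Fact 2 gives
$$N\le\text{output size}=O(N+g(w)).\tag{4}$$

### 5.1 Upper bound

Identify the right-hand side of each new rule with one of the replaced occurrences. Segments are then disjoint intervals of $w$, and they are only ever subdivided or discarded.

Fix an integer $\Lambda\ge2$. For $\mu=\Lambda^i$, consider the *stage* in which the chosen lengths lie in $(\mu,\Lambda\mu]$. Call a cut *wide* if, just before its step, its segment extends at least $\mu$ letters beyond the occurrence on some side. The occurrence together with these $\mu$ letters is its *region*.

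*A stage has $O(g(w)\Lambda^2)$ wide cuts.* For a wide cut of length $k$, choose a copy of its region that covers one of the gaps of Fact 2, at some offset $o$. The *type* of the cut consists of that gap, $\lfloor2o/\mu\rfloor$ and $\lfloor2k/\mu\rfloor$. There are $O(g(w)\Lambda^2)$ types.

Take two cuts of one type, with lengths $k,k'$. Their regions have a common factor longer than $\min(k,k')+\mu/2>\max(k,k')$. Just before the earlier step, both regions lie in segments. So they must intersect in $w$, or a longer repeat would have been available.

The two replaced occurrences are nevertheless disjoint. Within one step this holds by definition. For different steps it holds because the later region is too long to fit inside the earlier occurrence.

Among four disjoint occurrences, each longer than $\mu$, the outer two have disjoint regions. Hence each type has at most three cuts, which proves the claim.

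Now count the segments longer than $\mu$. A cut that is not wide lowers this number by one, and a wide cut raises it by at most one. Each step adds one such segment as its new rule and makes at least two cuts. If $N$ cuts precede the stage, and the stage has $N'$ cuts of which $V$ are wide, then
$$0\le(1+2N)-(N'-V)+V+N'/2 .$$
Thus $N+N'\le5N+O(g(w)\Lambda^2)$. There are at most $\lceil\log n/\log\Lambda\rceil$ stages. Taking $\log\Lambda=\lceil\sqrt{\log n}\,\rceil$ and using (4) gives the upper bound in Theorem 1(c). ∎

### 5.2 Lower bound

Given $q$ nested intervals of a word, LongestMatch leaves the $2(q-1)$ differences between consecutive ones. We arrange for these differences to fall into new nested families, so that their number nearly doubles at each of $k$ levels.

**The words.** Let $k\ge2$ and $q=2^{k+1}$, and identify $\mathbb Z_q$ with $\{0,\dots,q-1\}$. Let $X_0$ consist of $q-1$ distinct letters. For $1\le j\le k$, with $X=X_{j-1}$, define
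$$\text{a }site\ \ Z=\#X\#X\#X\#,\qquad\text{a }spacer\ \ F=\#X\#X\#X\#X\#.$$
The word $X_j$ consists of $q(q^2+3)$ sites separated by spacers. Every $\#$ is a different new letter, called a *level-$j$ letter*.

The middle copy of $X$ in a site is its *slot*. The ends of sites are the *grid points* of $X_j$, and a *grid interval* joins two of them. For an interval with both ends in sites, its *span* is the difference between the indices of those sites.

The sites form $q$ consecutive *layers* $0,\dots,q-1$, each with $q^2+3$ sites. Name the first $q^2$ sites of layer $i$ by the triples $(i,u,z)$ with $u,z\in\mathbb Z_q$.

**Points and edges.** For $p\in\mathbb Z_q^3$ and $i,y\in\mathbb Z_q$ we define a gap $P_j(p;i,y)$ of $X_j$. Put $P_0(p;i,y)=i$. For $j\ge1$, write $p=(a,b,c)$ and $\kappa=2^{j-1}$, and consider the site
$$\sigma=(i,u,z),\qquad u=y+\kappa i^2,\qquad z=ai+bu+c .$$
For $i=0$ the point is the right end of this site, and for $i=q-1$ it is the left end. Otherwise it is the gap $P_{j-1}(\sigma;i',y')$ of the slot, where
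$$(i',y')=\begin{cases}(b,\,-a-2\kappa ib)&i\text{ even},\\ (q-1-b,\;a+2\kappa ib)&i\text{ odd}.\end{cases}$$
At every level, points with larger $i$ lie strictly further right.

Define sets of slopes by $\Theta_k=\{0\}$ and $\Theta_{j-1}=\Theta_j\pm2^{j-1}$. The set $\Theta_j$ has $2^{k-j}$ elements, distinct modulo $q$.

A *line of level $j$ in plane $p$* is a sequence of points $P_j(p;i,y_0+\tau i)$, $0\le i<q$, with $\tau\in\Theta_j$. An *edge* is the interval between two consecutive points of a line. For $j\ge1$, edges have span between 4 and $2q^2+2$. A *bundle* is the set of all edges whose ends lie in a given pair of sites.

**Lemma 11.** *Let $j\ge1$. A nonempty bundle with sites $\sigma,\sigma'$ consists of $q$ strictly nested edges. Their left ends coincide if $\sigma$ is in layer 0, and otherwise form a level-$(j-1)$ line in plane $\sigma$. Their right ends coincide if $\sigma'$ is in layer $q-1$, and otherwise form a level-$(j-1)$ line in plane $\sigma'$. Every level-$(j-1)$ line whose plane has first coordinate in $[1,q-2]$ arises exactly once.*

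*Proof.* Let $\sigma=(i,u,z)$ and $\sigma'=(i+1,u',z')$. An edge of slope $\tau$ in plane $(a,b,c)$ that starts in $\sigma$ ends in $\sigma'$ exactly when
$$u'-u=\tau+\kappa(2i+1),\qquad z'-z=a+b(u'-u).$$
So the sites determine $\tau$, and each $b$ gives exactly one edge. Moreover,
$$a+2\kappa ib=z'-z-b(\tau+\kappa),\qquad a+2\kappa(i+1)b=z'-z-b(\tau-\kappa).$$
Hence the left ends lie on a line of slope $\tau+\kappa$, and the right ends on a line of slope $\tau-\kappa$. Since $i$ and $i+1$ have different parities, the two ends move in opposite directions as $b$ grows. This gives the nesting.

Varying $z'$ with $\sigma,\tau$ fixed gives each line of slope $\tau+\kappa$ in plane $\sigma$ once. Varying $z$ with $\sigma',\tau$ fixed gives each line of slope $\tau-\kappa$ in plane $\sigma'$ once. ∎

In particular, level $j\ge1$ has $2^{k-j}q^4(q-1)$ distinct edges.

**The input.** Join the following words by letters that occur only once:

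- all edges of level $k$;
- for $1\le j<k$, all level-$j$ edges whose plane has first coordinate $0$ or $q-1$;
- for $1\le j\le k$, all grid intervals of $X_j$ of span at most $3q^2$.

These are $O(kq^5)$ factors of $X_k$. The word $X_k$ has a binary grammar of size $O(kq^3)$ and depth $O(k^2)$, so each factor costs $O(k^2)$. Thus $g=O(k^3q^5)$, and the input has length $2^{O(k^2)}$.

**The execution.** *Stage $j$* consists of the steps whose chosen length lies in $(|X_{j-1}|,|X_j|]$. We maintain this invariant at the start of stage $j$:

> Each letter of level above $j$ occurs at most once. Treating these letters and the joining letters as delimiters, the segments are: every level-$j$ edge, once; some grid intervals of $X_j$, including all those of span at most $3q^2$; and the untouched input words of lower levels.

It holds for $j=k$. In stage $j$, every chosen string contains a level-$j$ letter, so it has a unique position in $X_j$. A step therefore takes a longest intersection $I$ of two segments, viewed as intervals of $X_j$. It cuts $I$ out of every segment containing it and keeps one copy of $I$. Segments of length at most $|X|$, where $X=X_{j-1}$, take no part.

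We use the following observation.

> (†) Once all repeats are shorter than a grid interval $A$ of span at most $3q^2$, no segment properly contains $A$.

Indeed, $A$ remains a segment until this first happens. At that moment no other segment contains it, and later segments are subintervals of earlier ones.

Since $|F|>|Z|$, intervals of larger span are longer. So the stage proceeds in *rounds* of decreasing span $d$. We claim that after round $d$, for $4\le d\le3q^2$, the edges of span less than $d$ are untouched, and every other segment of span at least 2 is a grid interval of span at most $d$.

Rounds $d\ge3q^2$ involve only grid intervals, so (†) gives the claim for $d=3q^2$. In a later round $d$, the segments being cut have span $d$ or $d+1$. The leftover pieces therefore have span at most 1. At the end of the round, by (†), each segment of span at least $d$ is a minimal grid interval of span $d$. This proves the claim.

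Now follow a bundle $E_1\supset\dots\supset E_q$ through its round. It can interact only with grid intervals and with intersections formed at its own pair of sites.

A grid interval either contains $E_1$ or meets it in fewer than $|E_q|$ letters. Indeed, in the second case it misses at least $|X|+2$ letters at one end of $E_q$, while $E_1$ exceeds $E_q$ by at most $|X|$ letters at the other end.

So the first steps affecting the bundle choose $E_1$, if a grid interval contains it, and then $E_2,\dots,E_q$ in order. These last $q-1$ steps leave exactly the differences between consecutive members. By Lemma 11, over all bundles, these are the level-$(j-1)$ edges whose planes have first coordinate in $[1,q-2]$. They lie within slots, so they are not touched again in this stage.

Let $j\ge2$. Every other segment produced in the stage has its ends at grid points of $X_j$, or at ends of some $E_1$ or $E_q$. An end of the latter kind that lies in a slot is the first or last point of a line, and hence a grid point of $X_{j-1}$.

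A segment containing a level-$j$ letter therefore contains the whole spacer, or the whole factor $\#X\#$ beside a slot, in which that letter lies. These factors are longer than $X$. So at the end of the stage each level-$j$ letter occurs at most once. Splitting at these letters leaves grid intervals of $X_{j-1}$. This establishes the invariant for stage $j-1$.

Finally, each of the $2^{k-1}q^4(q-1)$ edges of level 1 is cut in stage 1. By (4), the ratio is $\Omega(2^k/k^3)$ on an input of length $2^{O(k^2)}$. This completes Theorem 1(c). ∎

## 6. What remains open

For RePair, a factor $\sqrt{\log\log n}$ remains in the exponent. For Greedy, the exponent of $n$ lies between $1/5$ and $2/3$. We have not extended the lower bounds to fixed alphabets, and we do not know whether some other global algorithm has a polylogarithmic ratio.
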